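\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\rev}{\mathrm{rev}}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Hom}{Hom}

\title{Knotted surfaces that need many stabilizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that no fixed number of unknotted tori suffices to make stably isotopic surfaces in the four-sphere isotopic. The obstruction comes from the Hopf exact sequence of the branched double cover, with coefficients in a family of representations.
\end{abstract}
\maketitle

The simplest way to change a knotted surface\footnote{Surfaces in $S^4$ are closed, connected and locally flat. Two of them are \emph{equivalent} if some homeomorphism of $S^4$ carries one to the other, with no condition on orientations.} in $S^4$ is to \emph{stabilize} it, that is, to take its connected sum with the unknotted torus $T$. Surfaces $S$ and $S'$ are \emph{stably isotopic} if $S\# nT$ and $S'\# nT$ are isotopic for some $n$. As with Wall's stabilization theorem for four-manifolds \cite{Wall}, one would like to know how large $n$ has to be. Baykur and Sunukjian showed that one stabilization undoes many constructions of exotic surfaces \cite{BS}. Pairs that need many handles are known among surfaces with boundary \cite{Guth} and among closed surfaces in other four-manifolds \cite{Auckly}. Miller and Powell found 2-knots that need many \emph{non-local} handles to become isotopic \cite{MP}, but these have different groups and so are not stably isotopic. We know of no stably isotopic pair in $S^4$ that has been shown to need even two stabilizations.

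\begin{question}[Stabilization problem for knotted surfaces]
Do stably isotopic surfaces in $S^4$ become isotopic after one stabilization? Is there any number of stabilizations that always suffices?
\end{question}

We answer both parts in the negative, in the smooth and in the topological category. The corresponding questions for closed four-manifolds and for 2-complexes were settled very recently in \cite{Depth}. We do not use that work, and examples of four-manifolds do not by themselves give surfaces: a branched double cover has finite first homology and an involution with quotient $S^4$, and the stable diffeomorphism has to respect the involution.

Our method comes from Lidman and Piccirillo's work on irreducibility \cite{LP}. Write $\Sigma_2(S)$ for the branched double cover. Suppose that $S$ is the double of a ribbon surface, that $H_2(\pi_1(\Sigma_2(S)))$ is as large as possible, and that $U$ is unknotted. They observe that the Hopf sequence then cuts $H_2(\Sigma_2(S\# U))$ into a part determined by the group, a dual part made of square zero spheres, and a remainder contributed by $U$. They use the rank of the remainder, which cannot separate stably isotopic surfaces. We make the same decomposition over a whole family of representations. An equivalence then acts on the remainder by a family of small matrices, and families of small matrices carry no cohomology in high degrees.

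We need some notation. Let $\pi$ be a group with a finite 3-dimensional Eilenberg--MacLane space $E$. A \emph{family of rank $d$} is a continuous map $\rho\colon V\to\Hom(\pi,U(d))$, where $V$ is a finite connected complex. The twisted cellular chains $C_*(E;\rho)$ form a based free complex over the ring $R$ of continuous functions $V\to\CC$. Call $\rho$ \emph{tight} if $\partial_3=0$ in this complex. An invertible matrix $A$ over $R$ is a map from $V$ to a general linear group. Let $\gamma_\ell(A)\in H^{2\ell-1}(V;\Z)$ be the pullback of the primitive class that transgresses to the Chern class $c_\ell$. This defines a homomorphism on $K_1(R)$. It vanishes on constant matrices and on matrices of size less than $\ell$, and it satisfies $\gamma_\ell(A^*)=-\gamma_\ell(A)$, where $A^*$ is the conjugate transpose. For a chain equivalence $g$ we write $\gamma_\ell(g)$ for $\gamma_\ell$ of its torsion. If $g$ is an isomorphism, this is $\sum(-1)^i\gamma_\ell(g_i)$.

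If $S$ is the double of a ribbon surface in $B^4$, then $\Sigma_2(S)$ is the double of a 2-handlebody $W$. By a \emph{spine} of $S$ we mean a finite 2-complex homotopy equivalent to $W$.

\begin{theorem}
Suppose that $\pi$ is freely indecomposable, that $\Wh(\pi)=0$, and that $\rho$ is a tight family of rank $d$. Let $S$ and $S'$ be doubles of ribbon surfaces with spines $X$ and $X'$ such that $\chi(X)=\chi(X')=\chi(E^{(2)})$. Let $f\colon X\to E^{(2)}$ and $f'\colon X'\to E^{(2)}$ be cellular maps inducing isomorphisms on $\pi_1$.

If $S\# K$ is equivalent to $S'\# K'$, where $\chi(K)=\chi(K')=2-m$ and $m<b_2(\pi)$, then there is an outer automorphism of $\pi$ each of whose representatives $\theta$ satisfies
\[
2\gamma_\ell(f';\rho)=2\gamma_\ell(f;\rho\theta)+2\gamma_\ell(\theta_3)\qquad\text{for all }\ell>d\max(m,1).
\]
\end{theorem}

Here $\gamma_\ell(f;\rho\theta)$ refers to the chain map that $f$ induces with coefficients in $\rho\theta$, and $\theta_3\colon C_3(E;\rho\theta)\to C_3(E;\rho)$ is induced by a cellular map of $E$ realizing $\theta$. The Proposition below shows that all three terms are defined. The surfaces $K$ and $K'$ may be knotted or non-orientable, and they may differ. So our examples do more than the Question asks.

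\begin{corollary}
For every $k\geq1$ there are smooth orientable surfaces $S$ and $S'$ in $S^4$ such that $S\#(4k+3)T$ and $S'\#(4k+3)T$ are smoothly isotopic, but $S\# K$ and $S'\# K'$ are inequivalent for all surfaces $K,K'$ of Euler characteristic at least $2-2k$. In particular, $S\# kT$ and $S'\# kT$ are inequivalent.
\end{corollary}

Several ingredients have precedents. The class $\gamma_\ell(f;\rho)$ is a relative of Metzler's bias of a 2-complex \cite{Metzler}, which was applied to doubles by Kreck and Schafer \cite{KS} and by Hambleton and Nicholson \cite{HN}. Those invariants die after one stabilization. Lustig used $K_1$ to compare generating sets of a group, and built distinct 2-complexes by making a new letter commute with different generating sets \cite{Lustig1,Lustig2}. Generating sets that remain inequivalent after many stabilizations were found by Evans \cite{Evans}. The group $C$ below is modeled on those of Kapovich and Weidmann \cite{KW}, and the words $w_i$ on those of Rips \cite{Rips}.

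We begin by building the surfaces and deducing the Corollary from the Theorem. Next comes a short Proposition, which is where the Hopf sequence enters, and then the proof of the Theorem. At the end we vary the construction to get more than two surfaces.

\begin{proof}[Proof of the Corollary]
Put $n=4k+3$. For a large integer $L$, to be chosen below, let
\[
w_i(a,b)=\prod_{t=iL+1}^{(i+1)L}a^3b^{3t}.
\]
We use the sets of letters
\[
\mathcal C=\{a,b,x_{ij},y_i : 1\le i,j\le n\},\qquad \mathcal K=\{p_r,q_r: r=1,2,3\},
\]
together with two more letters $a_\xi,b_\xi$ for each $\xi\in\mathcal C\cup\mathcal K$. Take trivial disks in $B^4$: one with meridian $\mu_\xi$ for every letter $\xi$, and one more with meridian $\mu$. We also let $\xi$ stand for the word $\mu_\xi\mu^{-1}$, and we write $g\cdot z$ for $gzg^{-1}$. Set
\begin{gather*}
s_r=p_rq_r^{-1},\qquad g_i=\prod_{j=1}^n x_{ij}y_j^2x_{ij}^{-1},\qquad \nu_i=g_i\cdot\mu_{y_i},\\
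v_i=\nu_i\mu^{-1},\qquad h_i=\prod_{j=1}^n x_{ji}v_j^2x_{ji}^{-1}.
\end{gather*}
Consider the relations
\begin{gather}
\mu_{y_i}=(w_i(a,b)h_i)\cdot\nu_i,\tag{1}\\
s_r\cdot\mu=\mu,\qquad s_r\cdot\mu_\xi=\mu_\xi,\tag{2}\\
\mu_{a_\xi}=(w_1(a_\xi,b_\xi)a_\xi^2)\cdot\mu,\quad \mu_{b_\xi}=(w_2(a_\xi,b_\xi)b_\xi^2)\cdot\mu,\quad \mu_\xi=b_\xi\cdot\mu_{a_\xi},\tag{3}
\end{gather}
where $\xi$ runs over $\mathcal C$ in (2) and over $\mathcal C\cup\mathcal K$ in (3). Each relation says that some word $g$ conjugates the meridian of one disk to the meridian of a possibly equal disk. Realize it by an orientation-respecting band whose core represents $g$. The bands (3) join the disks in a tree, so the resulting ribbon surface is connected. Let $S$ be its double. It has genus $n+3(|\mathcal C|+1)$, and its group is presented by (1)--(3). Define $S'$ in the same way, but with the $n$ relations $s_3\cdot\mu_{y_i}=\mu_{y_i}$ replaced by
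\[
s_3\cdot\nu_i=\nu_i .
\]

\emph{The surfaces are stably isotopic.} The band for $s_3\cdot\mu_{y_i}=\mu_{y_i}$ and the band for $s_3\cdot\nu_i=\nu_i$ both have their ends on the disk $y_i$. Their cores represent $s_3$ and $g_i^{-1}s_3g_i$. These are equal in the group of $S$, by (2). They are also equal in the group of $S'$. Indeed, there $s_3$ commutes with $\mu$, $a$, $b$, the $x_{ij}$ and the $\nu_i$, hence with the $\mu_{y_i}$ by (1), and hence with $g_i$.

Let $S^+$ be the double of the ribbon surface that has both sets of bands. It is obtained from either $S$ or $S'$ by attaching $n$ orientable 1-handles. The core of each is homotopic to the core of a handle already present, and so lies in the peripheral subgroup. By Boyle's classification \cite{Boyle}, an orientable 1-handle on a connected oriented surface is determined up to isotopy by the double coset of its core with respect to the peripheral subgroup. So these handles are trivial, and $S\# nT$, $S^+$ and $S'\# nT$ are smoothly isotopic.

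\emph{The spines.} The double cover of $B^4$ branched over the disks is a 1-handlebody. Its group consists of the words of even length in the meridians, modulo the squares of the meridians, and is free on the letters. A band for $g\cdot z=z'$ lifts to a 2-handle attached along $(g\cdot z)z'$; see \cite{Montesinos}. If $g$ is a word in the letters, then modulo the squares of the meridians $\mu g^{-1}\mu$ is the word $g^{\rev}$ obtained by writing $g$ backwards. Thus
\[
g\cdot\mu=gg^{\rev}\mu,\qquad g\cdot\mu_\xi=g\xi g^{\rev}\mu,\qquad v_i=g_iy_ig_i^{\rev}.
\]
The first relation in (2) becomes $s_r^{\rev}=s_r^{-1}$, or $p_r^2=q_r^2$. We use it to simplify the second, which only changes attaching maps by homotopies. So $S$ has as a spine the presentation complex $X$ whose generators are the letters and the $s_r$, with relations
\begin{gather}
y_i=w_ih_iv_ih_i^{\rev}w_i^{\rev},\tag{$1'$}\\
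s_r=p_rq_r^{-1},\qquad p_r^2=q_r^2,\qquad [s_r,\xi]=1,\tag{$2'$}\\
a_\xi=w_1a_\xi^4w_1^{\rev},\qquad b_\xi=w_2b_\xi^4w_2^{\rev},\qquad \xi=b_\xi a_\xi b_\xi.\tag{$3'$}
\end{gather}
The arguments of the $w_i$ and the ranges of $\xi$ are as before. A spine $X'$ of $S'$ is obtained by replacing $[s_3,y_i]$ with $[s_3,v_i]$.

\emph{The group.} Let $C$ be the group with generators $\mathcal C$ and relations $(1')$, and let $Z$ be its presentation complex. Let $B_\xi$ be the group with generators $a_\xi,b_\xi$ and the first two relations of $(3')$. For large $L$ these presentations satisfy $C'(1/6)$ and have no proper powers. To see this, consider a subword of a cyclic relator which contains two consecutive complete $b$-syllables with exponents differing by $3$. Such a subword determines the relator, its own position, and the direction of reading. So pieces have length $O(L)$, while relators have length at least $L^2$.

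Fix such an $L$. The presentation complexes are then aspherical, the groups are torsion-free and hyperbolic, and the generators and the words $b_\xi a_\xi b_\xi$ are non-trivial by Greendlinger's lemma \cite[Chapter V]{LS}. Therefore $\pi=\pi_1(X)$ is the group of a tree of groups with infinite cyclic edge groups. Its vertex groups are
\[
P=C\times F(s_1,s_2,s_3),
\]
three Klein bottle groups $\langle p_r,q_r\mid p_r^2=q_r^2\rangle$, and the $B_\xi$.

Let $E$ be obtained from $X$ by adding the $3n$ three-cells of $Z\times(S^1\vee S^1\vee S^1)$. It is aspherical, and $E^{(2)}=X$. Take $f$ to be the identity. Take $f'$ to be the identity on the common cells, and let it send the cell $[s_3,v_i]$ to the torus $v_i\times s_3$. By $(1')$ the elements $a,b,x_{ij},v_i$ generate $C$, so $f'$ is an isomorphism on $\pi_1$.

We check the hypotheses on $\pi$. The Whitehead group vanishes for torsion-free products of hyperbolic groups and for torsion-free CAT(0) groups \cite{BL}. Its vanishing is preserved by amalgamation over $\Z$ \cite{Waldhausen}. So $\Wh(\pi)=0$.

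Each vertex group is freely indecomposable and not cyclic. For $B_\xi$ this follows from Grushko's theorem, because $B_\xi$ is a non-trivial torsion-free group with two generators and finite abelianization. In an action of $\pi$ on a tree with trivial edge stabilizers, each vertex group therefore fixes exactly one point. Adjacent vertex groups intersect non-trivially, so they fix the same point. Hence $\pi$ is freely indecomposable.

Finally $b_1(X)=0$ and $b_2(X)$ is the genus of $S$, so
\[
b_2(\pi)\geq n+3(|\mathcal C|+1)-3n>2k.
\]

\emph{The family.} Take $V=SO(n)$. For $A\in V$ define $\varphi_{ij}\in[\arccos\frac14,\frac{2\pi}3]$ by
\[
\delta_{ij}+4\cos\varphi_{ij}=A_{ij},
\]
and define a character $\psi$ of the free group on $\mathcal C$ by
\[
\psi(a)=\psi(b)=e^{2\pi\sqrt{-1}/3},\qquad \psi(x_{ij})=e^{\sqrt{-1}\varphi_{ij}},\qquad \psi(y_i)=1.
\]
It descends to $C$. Write $d$ for the Fox differential evaluated at $\psi$, which is additive on $\ker\psi$. Since $d(a^3)=d(b^3)=0$, we have $dw_i=dw_i^{\rev}=0$. Also $d(x_{ij}^{\pm1}y_j^2x_{ij}^{\mp1})=2\psi(x_{ij})^{\pm1}dy_j$. The $v_j$ are palindromes, so the same computation applies to $h_i$ and $h_i^{\rev}$. We get
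\begin{equation}
dv_i=\sum_jA_{ij}\,dy_j,\qquad d(h_iv_ih_i^{\rev})=\sum_jA_{ji}\,dv_j=dy_i.\tag{4}
\end{equation}
So $\partial_2=0$ in $C_*(Z;\psi)$. The same formulas hold for $\bar\psi$. In particular $H_2(C;\psi)\ne0$, and $C$ is not free.

Define $\rho$ with values in $SU(2)$ as follows. On $C$ it is $\psi\oplus\bar\psi$. It is trivial on $p_r$, $q_r$ and $s_r$, and on $B_\xi$ when $\xi$ is one of $y_i,p_r,q_r$. For the remaining $\xi$, the matrix $\rho(\xi)$ is diagonal with angle $\varphi\in[\arccos\frac14,\frac{2\pi}3]$. View $SU(2)$ as the unit quaternions and put
\[
\rho(a_\xi)=-\tfrac12+\tfrac{\sqrt3}2u,\qquad \rho(b_\xi)=-\tfrac12+\tfrac{\sqrt3}2u',
\]
with $u,u'$ imaginary unit quaternions. These elements have order three, so the relations of $B_\xi$ hold. The real part of $\rho(b_\xi a_\xi b_\xi)$ is $\frac14+\frac34\langle u,u'\rangle$. Choose $u,u'$ continuously in $\varphi$ so that this equals $\cos\varphi$. The axis of $\rho(b_\xi a_\xi b_\xi)$ then traces a path in $S^2$. Conjugating by a lift of that path to $SU(2)$, we arrange that $\rho(b_\xi a_\xi b_\xi)=\rho(\xi)$.

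This defines a family of rank $2$. It is tight, because the $s_r$ act trivially and $\partial_2=0$ in $C_*(Z;\rho)$. By (4), the chain map induced by $f'$ is an isomorphism which differs from the identity only by a block $A\oplus A$ in degree two.

Put $\ell=n-1=4k+2$. The class $c_\ell$ restricts on $BSO(n)$ to $\pm p_{\ell/2}$, and this Pontryagin class is one of the polynomial generators of $H^*(BSO(n);\Z/3)$. So $\gamma_\ell(A)$ reduces to one of the exterior generators of $H^*(SO(n);\Z/3)$. Thus
\begin{equation}
\gamma_\ell(f';\rho)=\pm2\gamma_\ell(A)\not\equiv0\pmod 3.\tag{5}
\end{equation}

\emph{Automorphisms.} We claim that every outer automorphism of $\pi$ has a representative $\theta$ which preserves both factors of $P$. Let $P$ act on a tree with cyclic edge stabilizers. If an element of one factor were hyperbolic, the other factor would act on its axis by translations with cyclic kernel. This is impossible, since both factors contain non-abelian free groups. So each factor, being finitely generated, fixes a vertex. That vertex is unique, and so it is fixed by all of $P$.

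Apply this to the Bass--Serre tree of $\pi$. No vertex group other than $P$ contains a product of two non-abelian free groups. So any automorphism, and also its inverse, takes $P$ into a conjugate of $P$. As $P$ fixes only one vertex, we can compose with an inner automorphism to get $\theta(P)=P$.

The elements of $P$ with non-abelian centralizer are exactly those that lie in one of the two factors. So $\theta(C)$ lies in the union of the factors, and hence in one of them. Since $C$ is not free, $\theta(C)\subset C$. The same holds for $\theta^{-1}$. So $\theta$ preserves $C$ and its centralizer $F(s_1,s_2,s_3)$, which proves the claim.

The family $\rho\theta$ is tight by the Proposition below. For both $\rho$ and $\rho\theta$ we therefore have
\[
C_3(E)=H_3(E)=H_2(Z)\otimes\CC^3=C_2(Z)\otimes\CC^3.
\]
By the claim, $\theta_3$ is the tensor product of a matrix $M$ over $R$ with a constant invertible $3\times3$ matrix. The latter can be joined to the identity in $GL_3(\CC)$, so $\gamma_\ell(\theta_3)=3\gamma_\ell(M)$.

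Now suppose that $S\#K$ and $S'\#K'$ are equivalent, with $K$ and $K'$ as in the statement. Then $\chi(K)=\chi(K')=2-m$ with $m\le2k$, so the Theorem applies with our $\ell$. Since $f$ is the identity, it gives $2\gamma_\ell(f';\rho)=6\gamma_\ell(M)$. This contradicts (5).
\end{proof}

To prepare for the Theorem, we show that tightness makes the twisted homology of a spine depend only on the group. It plays the role of the hypothesis on $H_2(\pi_1(\Sigma_2(S)))$ in \cite{LP}.

\begin{proposition}
Let $\rho$ be tight. Let $X$ be a finite 2-complex with $\chi(X)=\chi(E^{(2)})$, and let $f\colon X\to E^{(2)}$ induce an isomorphism on $\pi_1$. Then for every automorphism $\theta$ of $\pi$, the family $\rho\theta$ is tight, $\theta_3$ is invertible, and $f$ induces a chain equivalence $C_*(X;\rho\theta)\to C_*(E^{(2)};\rho\theta)$.
\end{proposition}

\begin{proof}
Work first at a single point of $V$. The automorphism gives an isomorphism $H_3(E;\rho\theta)\to H_3(E;\rho)=C_3(E;\rho)$. Counting dimensions, we see that $\rho\theta$ is tight and that this isomorphism is $\theta_3$.

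With coefficients in $\rho\theta$ we now have $H_i(E^{(2)})=H_i(\pi)$ for $i\le2$. So $f$ is an isomorphism on $H_0$ and $H_1$. It is onto on $H_2$ by the Hopf exact sequence
\[
\pi_2(X)\otimes_{\Z\pi}\CC^d\to H_2(X;\rho\theta)\to H_2(\pi;\rho\theta)\to0.
\]
The Euler characteristics agree, so $f$ is an isomorphism on $H_2$ as well. The mapping cone of $f$ is thus a bounded complex of vector bundles over $V$ which is exact at every point. Such a complex is contractible.
\end{proof}

For the Theorem we split the chains of the branched double cover into three pieces, and use the Proposition to see how a homeomorphism acts on two of them.

\begin{proof}[Proof of the Theorem]
Let $N=\Sigma_2(K)$. This is a closed oriented topological four-manifold with $b_1(N)=0$ and $b_2(N)=m$. Put $Y=\Sigma_2(S\#K)=\Sigma_2(S)\#N$, and define $N'$ and $Y'$ in the same way. The equivalence lifts to a homeomorphism $\Phi\colon Y\to Y'$, which induces an isomorphism
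\[
\pi*\pi_1(N)\to\pi*\pi_1(N').
\]
These groups have no infinite cyclic free factors, as $b_1(Y)=0$. So the isomorphism matches up the conjugacy classes of the indecomposable factors in their Grushko decompositions. By the Hopf sequence, $b_2(\pi_1(N'))\le m<b_2(\pi)$, so no free factor of $\pi_1(N')$ is isomorphic to $\pi$. Hence $\pi$ goes to a conjugate of $\pi$, and the normal closure of $\pi_1(N)$ goes onto that of $\pi_1(N')$. Passing to quotients gives an automorphism $\theta$ of $\pi$. Any representative of its outer class arises from a suitable path between basepoints.

Give $Y$ coefficients in $\Z\pi$ by killing $\pi_1(N)$. Write $\Sigma_2(S)=W\cup W$, and form the sum with $N$ in the second copy. Let $c\colon Y\to W\simeq X$ collapse the punctured copy $N^\circ$ of $N$ and then fold the two copies of $W$ together. Let $D$ be a finite free complex over $\Z$ equivalent to the reduced chains of $N^\circ$. We have a chain map
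\begin{equation}
C_*(X)\oplus(D\otimes\Z\pi)\oplus C^{4-*}(X)\longrightarrow C_*(Y).\tag{6}
\end{equation}
It is given on the first summand by including the first copy of $W$, on the second by including $N^\circ$, and on the third by $c^!(z)=c^*(z)\cap[Y]$.

This map is an equivalence. Indeed, the collapse $Y\to\Sigma_2(S)$ has degree one, so on homology it is split onto by its transfer, with kernel $H_*(D\otimes\Z\pi)$. For $\Sigma_2(S)$, the fold splits the homology sequence of the pair $(\Sigma_2(S),W)$. The third summand maps isomorphically onto the relative homology, by Lefschetz duality for the second copy of $W$.

Under (6), the map $c_*$ is homotopic to the projection onto the first summand. This is because $c$ is constant on $N^\circ$ and $c_*c^!(z)\simeq z\cap c_*[Y]$, where $c_*[Y]\in H_4(X;\Z)=0$.

Do the same for $Y'$. Then $\Phi$ gives a $\theta$-semilinear equivalence between two finite based free $\Z\pi$-complexes. Since $\Wh(\pi)=0$, its torsion has the form $\pm g$ with $g\in\pi$. Now take coefficients in $\rho\theta$ on $Y$ and in $\rho$ on $Y'$. The matrix $\pm\rho(g)$ has size $d<\ell$, so
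\begin{equation}
\gamma_\ell(\Phi_*)=0.\tag{7}
\end{equation}
The complex $D\otimes\CC$ is equivalent to $H_2(N;\CC)$, placed in degree two. We can therefore replace the middle summand by
\[
Q=H_2(N;\CC)\otimes R^d,
\]
which is free of rank $md$, and likewise for $Y'$. The replacement has constant torsion, so (7) still holds.

Realize $\theta$ by a cellular homotopy equivalence of $E$. Both $\rho$ and $\rho\theta$ are tight, so its chain map is the direct sum of $\theta_3$ and an equivalence
\[
\theta_{\le2}\colon C_*(E^{(2)};\rho\theta)\to C_*(E^{(2)};\rho).
\]
The argument for (7) shows that $\gamma_\ell(\theta_{\le2})-\gamma_\ell(\theta_3)=0$. Using the Proposition, define a chain equivalence
\[
\phi=(f'_*)^{-1}\theta_{\le2}f_*\colon C_*(X;\rho\theta)\to C_*(X';\rho),
\]
where inverses are taken up to homotopy. Then
\begin{equation}
\gamma_\ell(\phi)=\gamma_\ell(f;\rho\theta)+\gamma_\ell(\theta_3)-\gamma_\ell(f';\rho).\tag{8}
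\end{equation}

The maps $f'c'\Phi$ and $\theta fc$ from $Y$ to $E$ agree on $\pi_1$, so they are homotopic. By tightness the projection $C_*(E;\rho)\to C_*(E^{(2)};\rho)$ is a chain map. Composing with it, we find that
\[
c'_*\Phi_*\simeq\phi\,c_*.
\]
The representations are unitary, so the dual statement is $\Phi^*c'^*\simeq c^*\phi^*$, where $\phi^*$ is the conjugate transpose of $\phi$. Since $\Phi_*[Y]=\pm[Y']$, naturality of the cap product gives
\[
\Phi_*c^!\phi^*\simeq\pm\,c'^{\,!}.
\]
These two homotopies determine the first row and the last column of $\Phi_*$ with respect to the splittings (6). So $\Phi_*$ is homotopic to a map of the form
\[
\begin{pmatrix}\phi&0&0\\ *&\beta&0\\ *&*&\pm(\phi^*)^{-1}\end{pmatrix}.
\]
The whole map and the outer diagonal entries are equivalences, so $\beta\colon Q\to Q'$ is an isomorphism. It is a matrix of size $md<\ell$, and hence $\gamma_\ell(\beta)=0$.

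Duality exchanges the degrees $i$ and $4-i$, which have the same parity. So the torsion of $\phi^*$ is the conjugate transpose of that of $\phi$, and $\gamma_\ell((\phi^*)^{-1})=\gamma_\ell(\phi)$. Torsion is additive along the diagonal of a triangular map, so (7) becomes
\[
0=\gamma_\ell(\phi)+\gamma_\ell(\beta)+\gamma_\ell(\phi)=2\gamma_\ell(\phi).
\]
Together with (8), this is the required identity.
\end{proof}

\begin{remark}
Every positive integer is the exact number of stabilizations needed by some pair, in either category. If the surfaces of the Corollary need exactly $e>k$, then $S\#(e-k)T$ and $S'\#(e-k)T$ need exactly $k$. Summing both surfaces with an unknotted projective plane gives stably isotopic non-orientable pairs that need at least $k$.

The examples have two limitations. They are not topologically equivalent, so they say nothing about the stabilization of exotic pairs. Their genus also grows quadratically in $k$, and we do not know whether there is a bound for stably isotopic 2-spheres.
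\end{remark}

Finally, a small change gives arbitrarily many surfaces that are all stably isotopic, and that remain pairwise inequivalent after sums with surfaces of Euler characteristic at least $2-2k$. Let the index $r$ run from $1$ to $3^J$, where $J\geq1$. For $0\le j\le J$, let $S_j$ be the surface in which the relations $s_r\cdot\mu_{y_i}=\mu_{y_i}$ are replaced by $s_r\cdot\nu_i=\nu_i$ for all $r\le3^j$. Let $f_j$ be the corresponding map of spines. As before, the $S_j$ are stably isotopic and the hypotheses of the Theorem hold.

Now $\gamma_\ell(\theta_3)$ is divisible by $3^J$. The chain map of $f_j$ differs from the identity by $3^j$ equal blocks, so $\gamma_\ell(f_j;\rho\theta)$ is divisible by $3^j$, and $\gamma_\ell(f_j;\rho)=\pm2\cdot3^j\gamma_\ell(A)$. An equivalence from $S_j\#K$ to $S_{j'}\#K'$ with $j>j'$ would thus make $4\cdot3^{j'}\gamma_\ell(A)$ divisible by $3^j$. The integral cohomology of $SO(n)$ has no $3$-torsion, so this again contradicts (5).

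\end{document}
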